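\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\title{Almost $t$-wise independence for block ciphers\\ with the inverse S-box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{letteredtheorem}{Theorem}
\renewcommand{\theletteredtheorem}{\Alph{letteredtheorem}}
\newtheorem{letteredcorollary}[letteredtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setting}{Setting}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
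\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Alt}{\operatorname{Alt}}

\begin{document}
\maketitle

\begin{abstract}
We study iterated block ciphers with a fixed, explicit S-box and IID round keys. Liu, Tessaro and Vaikuntanathan proved almost pairwise independence for such ciphers and left open almost $t$-wise independence for $t>2$. For the inverse S-box on $\F_q$ we prove it (i) for Feistel networks after $(4+o(1))t$ rounds when $t=q^{o(1)}$, which is optimal within a factor of two; (ii) for substitution--permutation networks on $n$ bits with an MDS mixing matrix after $O(tn)$ rounds over large fields, and after $\operatorname{poly}(t,n)$ rounds for every $t\le 2^n-2$; and (iii) for networks of any width with the S-box and wiring of AES after $O(n^6t)$ rounds, again for every $t\le 2^n-2$. The method treats a round key as the random phase of a shear, adapting a Fourier argument of Blumenthal and Cooperman for the Pierrehumbert flow.

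\bigskip
\noindent\textbf{2020 Mathematics Subject Classification:} Primary 94A60, 60J10; Secondary 11T23, 20B30, 37A25.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $(T_\omega)$ be a family of permutations of a finite set $V$, indexed by a \emph{round key} $\omega$, and consider the $r$-round cipher
\begin{equation}\label{eq:cipher}
  \Phi^r=T_{\omega_r}\circ\dots\circ T_{\omega_1},\qquad \omega_1,\omega_2,\dots \text{ IID uniform}.
\end{equation}
The cipher is \emph{almost $t$-wise independent} if, for any $t$ distinct inputs, the outputs are close in law to a uniform $t$-tuple of distinct points. This is an unconditional form of security: no test that looks at $t$ fixed plaintexts and their ciphertexts can tell $\Phi^r$ from a random permutation. The case $t=2$ covers differential and linear cryptanalysis, while $t=2^d$ covers differentials of order $d$.

In the ciphers used in practice, the nonlinear part of $T_\omega$ is a fixed public map, the \emph{S-box}, and the key enters only as a translation. Liu, Tessaro and Vaikuntanathan \cite{LTV} proved almost pairwise independence for ciphers of this kind, among them substitution--permutation networks (SPNs) built on the inverse S-box $x\mapsto x^{-1}$. They left open the following problem:
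\begin{quote}
\emph{Prove almost $t$-wise independence, for $t>2$, of a concrete cipher with independent round keys.}
\end{quote}
The results for larger $t$ that are known to us change the cipher. They choose the S-boxes at random \cite{LTV,LPTV}, or they delete most of the mixing layers \cite{LPTV,JLMPTV}.

Our starting point comes from fluid mixing. One step of the Pierrehumbert flow \cite{Pie} on the torus, followed by an exchange of the axes, is the map
\[
  (x_1,x_2)\mapsto (x_2+L\psi(x_1+\omega),\,x_1),
\]
with a shear profile $\psi$ and a random phase $\omega$. Over a finite field the same formula is a Feistel round with S-box $L\psi$ and key $\omega$. Blumenthal and Cooperman \cite{BC} recently gave a direct Fourier proof that this flow mixes. They average over the phase, estimate an oscillatory integral, and obtain a one-step contraction in a norm that penalizes a cone of bad frequencies. We show that this scheme has a finite-field version which works for $t$ points at once.

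We obtain:
\begin{itemize}
  \item[(i)] almost $t$-wise independence of an explicit Feistel network, in a number of rounds that is optimal up to a constant factor; and
  \item[(ii)] almost $t$-wise independence of SPNs with the inverse S-box, with no layer removed, in polynomially many rounds and for all $t\le |V|-2$.
\end{itemize}
Section \ref{subsec:setting} defines the ciphers and Section \ref{subsec:results} states the theorems. Earlier work is reviewed in Section \ref{subsec:discussion}.

\subsection{Setting}\label{subsec:setting}

\paragraph{Notation.}
Let $\F=\F_q$, and let $V=\F^m$ with standard basis $e_1,\dots,e_m$. The coordinates $x_1,\dots,x_m$ of $x\in V$ are called \emph{words}. The inverse S-box is
\[
  \iota(x)=x^{-1}\quad (x\neq0),\qquad \iota(0)=0 .
\]
The letters $C,c>0$ denote absolute constants, which may change from line to line.

\paragraph{The $t$-point Markov chain.}
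Let $X_t$ be the set of $t$-tuples of distinct points of $V$. Let $\Hc=\ell^2(X_t)$, and let $\Hc_0\subset\Hc$ consist of the functions with sum zero. A permutation $g$ of $V$ acts diagonally on $X_t$, and so defines a unitary operator by $U_g\one_\z=\one_{g\z}$. Every $U_g$ preserves $\Hc_0$, and we write $\|\cdot\|_0$ for the operator norm on $\Hc_0$. Set
\[
  \Lc=\E\,U_{T_\omega},\qquad
  \Delta_t(r)=\max_{\z\in X_t}\big\|\operatorname{Law}(\Phi^r\z)-\operatorname{Unif}(X_t)\big\|_{\rm TV}.
\]
The law of $\Phi^r\z$ is $\Lc^r\one_\z$, so Cauchy--Schwarz gives
\begin{equation}\label{eq:tv}
  \Delta_t(r)\le \tfrac12\,q^{mt/2}\,\|\Lc^r\|_0 .
\end{equation}

\paragraph{Basic assumptions: the round function.}
We consider the two standard designs.

\begin{setting}[Feistel network]\label{set:feistel}
Here $q$ is any prime power, $m=2$, and $\psi:\F\to\F$ is fixed. For $\omega\in\F$,
\[
  T_\omega(x_1,x_2)=(x_2+\psi(x_1+\omega),\,x_1).
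\]
\end{setting}

\begin{setting}[Substitution--permutation network]\label{set:spn}
Here $q=2^b$ with $b\ge5$, $m\ge2$, and the block length is $n=bm$. Fix an $\F_2$-affine bijection $A$ of $\F$ and a matrix $M\in GL_m(\F)$. Let $S$ apply $A\circ\iota$ to every word. For $\omega\in V$,
\[
  T_\omega(x)=MS(x+\omega).
\]
\end{setting}

\paragraph{Basic assumptions: the mixing layer.}
Call an invertible matrix of size at least $2$ \emph{full} if neither it nor its inverse has a zero entry. Every MDS matrix of size at least $2$ is full. In Setting \ref{set:spn} we always assume the following.
\begin{itemize}
  \item[(M)] There are two partitions of $\{1,\dots,m\}$, into \emph{input blocks} $B$ and corresponding \emph{output blocks} $B'$, such that $M$ maps each $\F^B$ onto $\F^{B'}$ by a full matrix. The graph on $\{1,\dots,m\}$ that joins two indices when they share an input block or an output block is connected.
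\end{itemize}
A full $M$ satisfies (M) with a single block. So does the ShiftRows--MixColumns layer of AES \cite{DR}, with any number of columns: the input blocks are the diagonals and the output blocks are the columns.

\subsection{Statement of results}\label{subsec:results}

\paragraph{(I) Feistel networks.}

\begin{letteredtheorem}\label{thm:feistel}
Assume Setting \ref{set:feistel}, and let $1\le t\le\sqrt q/4$ and $r\ge1$.
\begin{itemize}
  \item[(a)] If $\psi=A\circ\iota$, where $A$ is a bijection of $\F$ that is affine over the prime field, then
  \[
    \Delta_t(r)\le q^t\Big(\frac{4t}{\sqrt q}\Big)^{(r-1)/2}.
  \]
  \item[(b)] If $\psi(x)=x^d$ with $t\le d<\operatorname{char}\F$, then $\Delta_t(r)\le q^t(2d/\sqrt q)^{(r-1)/2}$.
  \item[(c)] For every $\psi$, we have $\Delta_t(r)\ge 1-2q^{\,r-2t}$.
\end{itemize}
\end{letteredtheorem}

For $t<\sqrt q/4$, part (a) gives $\Delta_t(r)\le\varepsilon$ as soon as
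\[
  r\ge 1+\frac{4\,\big(t+\log_q(1/\varepsilon)\big)}{1-2\log_q(4t)},
\]
while by part (c) about $2t$ rounds are needed. For example, take $128$-bit blocks ($q=2^{64}$) and $\varepsilon=2^{-128}$. Then $29$ rounds suffice for $t=4$, and $90$ rounds suffice for $t=16$. Part (b) with $d=3$ gives almost $3$-wise independence of the Feistel version of MiMC \cite{MiMC} over large prime fields, with independent keys.

\paragraph{(II) Substitution--permutation networks.}
Over a large field we obtain a spectral gap that is independent of all parameters.

\begin{letteredtheorem}\label{thm:large}
Assume Setting \ref{set:spn}, with $A=\mathrm{id}$ and $M$ full. If $\max\{t,m\}\le c\sqrt q$, then $\|\Lc^4\|_0\le1-c$. Consequently $\Delta_t(r)\le\varepsilon$ for all $\varepsilon\in(0,1)$ and
\[
  r\ge C\big(tn+\log(1/\varepsilon)\big).
\]
\end{letteredtheorem}

The next theorem pays a power of $q$. In exchange it allows all $t$, all $A$, and sparse wiring.

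\begin{letteredtheorem}\label{thm:all}
Assume Setting \ref{set:spn}. For every $1\le t\le 2^n-2$ we have $\|\Lc^4\|_0\le 1-c\,q^{-24}n^{-5}$. Consequently $\Delta_t(r)\le\varepsilon$ for all $\varepsilon\in(0,1)$ and
\[
  r\ge Cq^{24}n^5\big(tn+\log(1/\varepsilon)\big).
\]
\end{letteredtheorem}

For a fixed S-box, such as that of AES, and fixed $\varepsilon$, this is $O(n^6t)$ rounds. The range of $t$ cannot be enlarged, because every $T_\omega$ is an even permutation. Theorems \ref{thm:large} and \ref{thm:all} together remove all restrictions on the parameters.

\begin{letteredcorollary}\label{cor:poly}
Assume Setting \ref{set:spn}, with $A=\mathrm{id}$ and $M$ full. For all $1\le t\le2^n-2$ and $\varepsilon\in(0,1)$, we have $\Delta_t(r)\le\varepsilon$ whenever $r\ge C(tn)^C\log(2/\varepsilon)$.
\end{letteredcorollary}

\begin{remark}[Pointwise bounds]
All the upper bounds come from estimates on $\|\Lc^r\|_0$, and
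\[
  \big|\,|X_t|\,\P(\Phi^r\z=\z')-1\big|\le q^{mt}\|\Lc^r\|_0\qquad(\z,\z'\in X_t).
\]
So about twice as many rounds give multiplicative closeness to the uniform law. This also controls adversaries who make $t$ adaptive encryption and decryption queries.
\end{remark}

\begin{remark}[What is not proved]
As in \cite{LTV}, the round keys are independent; key schedules are not treated. Only Theorem \ref{thm:feistel} gives round counts of practical size. Theorem \ref{thm:all} is asymptotic in the width, and gives no useful numerical bound for AES itself. For general $A$ we do not know how to replace the factor $q^{24}$ by a power of $\log q$. We also do not treat the cubing S-box for $t>3$.
\end{remark}

\subsection{Discussion and Literature Review}\label{subsec:discussion}

\paragraph{Limited independence of iterated ciphers.}
When the components of a cipher are themselves random, much is known. Feistel networks with random or $t$-wise independent round functions were analyzed by Luby and Rackoff \cite{LR} and by Naor and Reingold \cite{NR}. Random reversible circuits were studied by Gowers \cite{Gow}, then in \cite{HMMR,BH}, and they have a spectral gap independent of $t$ \cite{CHHLMT}.

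The closest earlier work is \cite{LTV,LPTV,JLMPTV}. Besides the pairwise results, \cite{LTV} shows by the probabilistic method that most permutations give a $t$-wise independent key-alternating cipher in $t+o(t)$ rounds. Theorem \ref{thm:feistel} is an explicit counterpart. Liu, Pelecanos, Tessaro and Vaikuntanathan \cite{LPTV} treat SPNs with secret random S-boxes, for $t$ up to roughly $\sqrt q$. Theorem \ref{thm:large} reaches this range with the fixed S-box $\iota$, using more rounds. A random S-box can be simulated by many keyed inversions in a row \cite{LPTV,JLMPTV}, which gives results for a ``censored'' cipher with most mixing layers deleted. The pairwise bounds for AES were sharpened in \cite{BLS}. The round functions of AES generate the alternating group \cite{Wer}, but that fact alone gives no rate polynomial in $n$.

\paragraph{Random phases and character sums.}
Lemma \ref{lem:main} and Proposition \ref{prop:contract} are modeled on the cone estimate and the weighted norm of \cite[Section 2]{BC}, with Weil's bound in place of van der Corput's. The cone changes: here it consists of the $t$-point frequencies that no shear can detect. For two points, the simplification produced by averaging over keys is classical in cryptanalysis \cite{LMM,Nyb}. Weil's bound is a standard source of small-bias families \cite{AGHP}, and the small bias of shifted inversions, which underlies Lemma \ref{lem:main}(c), was used by Miles and Viola \cite{MV}.

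\paragraph{Challenges handled in this manuscript.}
A Feistel round uses only $\log_2q$ random bits, so in total variation it is far from a round with a random S-box. In operator norm, however, the two are within $2t/\sqrt q$, because all shears along one axis are diagonal in the same basis. Working in operator norm, we pay the factor $q^t$ in \eqref{eq:tv} only once.

An SPN has no visible shears. Moreover, inversions and translations act as M\"obius maps away from a few points, so they nearly preserve cross-ratios of four inputs. We proceed in two steps. First, four rounds of the unmodified cipher give a product of four orthogonal projections. If this product has norm close to one, then some vector is almost fixed by four subgroups, and hence by every short word in them. This is why no mixing layer has to be deleted. Second, we write the shears of Lemma \ref{lem:main} as short words, up to a negligible error. The tools here are known ones: an estimate for products of projections as in \cite{AALV}, comparison by word length \cite{DSC,Sha}, and an identity of Carlitz \cite{Car}.

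\subsection*{Plan for the paper}
Section \ref{sec:shears} proves the Fourier estimate for random shears and deduces Theorem \ref{thm:feistel}. Section \ref{sec:large} finds these shears inside an SPN and proves Theorem \ref{thm:large}. Section \ref{sec:all} proves Theorem \ref{thm:all} and Corollary \ref{cor:poly}; it replaces the Fourier estimate by exact generation.

\subsection*{Acknowledgement of AI Use}
This manuscript was written by a large language model.

\section{Mixing by Random Shears}\label{sec:shears}

\paragraph{Notation.}
Fix a nontrivial additive character $\chi$ of $\F$. For $1\le i\le m$ let $V_i=\{u\in V:u_i=0\}$. A function $\phi:\F\to V_i$ defines the \emph{shear}
\[
  s_\phi(x)=x+\phi(x_i).
\]
For fixed $i$ these shears form an abelian group. The average of $U_g$ over a group is the orthogonal projection onto its fixed vectors. We write $\Pi_i$ for the projection given by this group of shears. We write $\Lambda$ for the projection given by the group of maps $x\mapsto x+\lambda(x)e_1$, where $\lambda$ is a linear form in $x_2,\dots,x_m$.

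\paragraph{Plan for Section \ref{sec:shears}.}
Section \ref{subsec:prelim} compares a shear with a random phase to $\Pi_i$. Section \ref{subsec:ideal} bounds the overlap of $\Pi_1$ and $\Pi_2$. Section \ref{subsec:weighted} combines the two estimates in a weighted norm.

\subsection{Preliminaries}\label{subsec:prelim}

We use Weil's bound in the following form.

\begin{theorem}[{\cite{Wei}; see \cite{MM}}]\label{thm:weil}
Let $h\in\F(X)$ have exactly $k\ge1$ poles on the projective line over $\overline\F$, of orders $d_1,\dots,d_k$, all prime to the characteristic. Then
\[
  \Big|\sum_{x}\chi(h(x))\Big|\le(d_1+\dots+d_k+k-2)\sqrt q ,
\]
where $x$ runs over the points of $\F\cup\{\infty\}$ that are not poles.
\end{theorem}

\begin{lemma}[Main Lemma]\label{lem:main}
Let $t\le\sqrt q$, let $\phi:\F\to V_i$ be random, and put $\Sc=\E\,U_{s_\phi}$. Then $\Sc\Pi_i=\Pi_i\Sc=\Pi_i$. Moreover, with $\omega$ uniform in $\F$, the following bounds hold on $\Hc$.
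\begin{itemize}
  \item[(a)] If $m=2$, $V_i$ is identified with $\F$, and $\phi=\psi(\cdot+\omega)$ with $\psi$ as in Theorem \ref{thm:feistel}(a), then $\|\Sc-\Pi_i\|\le2t/\sqrt q$.
  \item[(b)] If instead $\psi$ is as in Theorem \ref{thm:feistel}(b), then $\|\Sc-\Pi_i\|\le d/\sqrt q$.
  \item[(c)] If $m\ge2$ and $\phi=\iota(\cdot+\omega)u$, where $u$ is uniform in $V_i$ and independent of $\omega$, then $\|\Sc-\Pi_i\|\le2t/q$.
\end{itemize}
\end{lemma}

\begin{proof}
We work on $\ell^2(V^t)$, of which $\Hc$ is a subspace invariant under every $U_g$. Write a point of $V^t$ as $(a_j,y_j)_{j\le t}$, where $a_j\in\F$ is the $i$-th word of the $j$-th point and $y_j\in V_i$. The functions
\[
  e_{\mathbf a,\xi}(\mathbf a',\mathbf y)=\one_{\{\mathbf a'=\mathbf a\}}\,\chi\Big(-\sum_{j}\xi_j\cdot y_j\Big),\qquad \mathbf a\in\F^t,\quad \xi\in V_i^t,
\]
form an orthogonal basis. For $a\in\F$ put $\xi(a)=\sum_{j:\,a_j=a}\xi_j$. Then
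\[
  U_{s_\phi}e_{\mathbf a,\xi}=\chi\Big(\sum_{a\in\F}\xi(a)\cdot\phi(a)\Big)\,e_{\mathbf a,\xi}.
\]
Define the cone
\[
  \Cc=\{(\mathbf a,\xi):\ \xi(a)=0\text{ for all }a\in\F\}.
\]
Averaging over all $\phi$ shows that $\Pi_i$ is the projection onto the modes in $\Cc$. The operator $\Sc$ is diagonal, with multiplier
\[
  \mu(\mathbf a,\xi)=\E\,\chi\Big(\sum_a\xi(a)\cdot\phi(a)\Big),
\]
and $\mu=1$ on $\Cc$. This proves the first assertion. It remains to bound $|\mu|$ off $\Cc$. There the set $Y=\{a:\xi(a)\ne0\}$ has size $k$ with $1\le k\le t$.

\emph{Case (a).} Write $A=A_0+A(0)$ with $A_0$ additive. For $\xi\neq0$ the map $y\mapsto\chi(\xi A_0y)$ is a nontrivial character, so it equals $\chi(\xi'y)$ for some $\xi'\neq0$. The constant $A(0)$ only contributes a factor of modulus one. We may therefore assume $A=\mathrm{id}$. The function $h(X)=\sum_{a\in Y}\xi(a)/(X+a)$ has $k$ simple poles. The sum $q\mu$ differs from the sum in Theorem \ref{thm:weil} by the term at $\infty$ and the $k$ terms with $-\omega\in Y$. Since $k\le\sqrt q$,
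\[
  q|\mu|\le(2k-2)\sqrt q+k+1\le2k\sqrt q .
\]

\emph{Case (b).} Here
\[
  h(X)=\sum_{a\in Y}\xi(a)(X+a)^d=\sum_{l=0}^d\binom dl X^{d-l}\sum_{a\in Y}\xi(a)a^l .
\]
By the Vandermonde determinant, the inner sum is nonzero for some $l\le k-1\le d-1$. The binomial coefficients are nonzero in $\F$. So $h$ is a nonconstant polynomial of degree at most $d<\operatorname{char}\F$, and $|\mu|\le(d-1)/\sqrt q$.

\emph{Case (c).} Averaging first over $u$ gives
\[
  \mu=\P\Big(\sum_{a\in Y}\iota(a+\omega)\,\xi(a)=0\Big).
\]
Some coordinate of $\sum_{a\in Y}\xi(a)/(X+a)$ is a nonzero rational function, and its numerator has degree at most $k-1$. Counting its zeros and the $k$ values with $-\omega\in Y$, we get $\mu\le(2k-1)/q$.
\end{proof}

\subsection{Shears with random profiles}\label{subsec:ideal}

The next lemma is a spectral form of the collision argument of \cite{LR,NR}.

\begin{lemma}\label{lem:ideal}
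Let $t\le\sqrt q$. For every $m\ge2$ we have $\|\Pi_2\Pi_1\Lambda\|_0\le t/\sqrt q$. If $m=2$, then also $\|\Pi_1\Pi_2\|_0=\|\Pi_2\Pi_1\|_0\le t/\sqrt q$.
\end{lemma}

\begin{proof}
Put $Q=\Pi_2\Pi_1\Lambda$ and $\beta=\binom t2/q$. View $Q$ as three steps of a Markov chain started at $\z\in X_t$.

Consider two of the $t$ points. If they differ outside the first word, then after the step $\Lambda$ their first words agree with probability $1/q$. Otherwise their first words differ, and still differ after this step. So after $\Lambda$ the $t$ first words are distinct with probability at least $1-\beta$. On that event the step $\Pi_1$ makes all the other words IID uniform. If the second words are then distinct, the step $\Pi_2$ makes all words other than the second IID uniform. Hence
\[
  Q\one_\z\ge(1-\beta)\,q^{-mt}\,\one_G,\qquad G=\{\text{tuples whose second words are distinct}\}.
\]
The right side does not depend on $\z$, and its mass is at least $(1-\beta)^2\ge1-2\beta$. It follows that $\|Qf\|_{\ell^1}\le2\beta\|f\|_{\ell^1}$ for $f\in\Hc_0$.

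Let $Q'$ be any average of operators $U_g$. It preserves $\Hc_0$ and does not increase the $\ell^1$ norm. So every eigenvalue of $QQ'$ on $\Hc_0$ has modulus at most $2\beta\le t^2/q$. Taking $Q'=Q^*$ proves the first bound. If $m=2$ then $\Lambda\Pi_2=\Pi_2$, so $Q\Pi_2=(\Pi_1\Pi_2)^*(\Pi_1\Pi_2)$. Taking $Q'=\Pi_2$ proves the second bound.
\end{proof}

\subsection{Contraction in a weighted norm}\label{subsec:weighted}

Assume Setting \ref{set:feistel}, and let $J$ exchange the two words. Then
\[
  \Lc=U_J\Sc,\qquad U_J\Pi_1U_J=\Pi_2,
\]
where $\Sc$ is as in Lemma \ref{lem:main} with $i=1$ and $\phi=\psi(\cdot+\omega)$. A single round does not contract the modes in the cone. However, the exchange $J$ moves almost all of their mass out of the cone. As in \cite{BC}, we record this with a weight.

\begin{definition}
For $\gamma\ge1$ and $f\in\Hc_0$, let $\|f\|_\gamma^2=\gamma\|\Pi_1f\|^2+\|f-\Pi_1f\|^2$.
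\end{definition}

\begin{proposition}\label{prop:contract}
Suppose that $t/\sqrt q\le\delta\le1$ and $\|\Sc-\Pi_1\|\le\delta$. Then, with $\gamma=1/\delta$,
\[
  \|\Lc f\|_\gamma^2\le2\delta\,\|f\|_\gamma^2\qquad\text{for all } f\in\Hc_0 .
\]
\end{proposition}

\begin{proof}
Write $f=f_0+f_1$ with $f_0=\Pi_1f$. Then $\Sc f=f_0+\Sc f_1$ is an orthogonal sum, and $\|\Sc f_1\|\le\delta\|f_1\|$. Therefore
\[
  \|\Lc f\|^2\le\|f_0\|^2+\delta^2\|f_1\|^2\le\delta\|f\|_\gamma^2 .
\]
By Lemma \ref{lem:ideal}, $\|\Pi_1U_Jf_0\|=\|\Pi_2\Pi_1f_0\|\le\delta\|f_0\|$. With Cauchy--Schwarz this gives
\[
  \|\Pi_1\Lc f\|^2\le\delta^2\big(\|f_0\|+\|f_1\|\big)^2\le\delta^2(1+\delta)\|f\|_\gamma^2 .
\]
Finally, $\|\Lc f\|_\gamma^2=\|\Lc f\|^2+(\gamma-1)\|\Pi_1\Lc f\|^2$, and $(\gamma-1)\delta^2(1+\delta)=\delta(1-\delta^2)\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:feistel}]
Take $\delta=2t/\sqrt q$ in case (a) and $\delta=d/\sqrt q$ in case (b). We may assume $\delta\le1$, since otherwise the claimed bound is trivial. Lemma \ref{lem:main} shows that Proposition \ref{prop:contract} applies. Iterating it, and using $\|f\|^2\le\|f\|_\gamma^2\le\delta^{-1}\|f\|^2$, we obtain
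\[
  \|\Lc^r\|_0^2\le2\,(2\delta)^{r-1}.
\]
Parts (a) and (b) now follow from \eqref{eq:tv}. For (c), the tuple $\Phi^r\z$ takes at most $q^r$ values, while $|X_t|\ge q^{2t}\big(1-\binom t2q^{-2}\big)\ge q^{2t}/2$.
\end{proof}

\section{Networks over Large Fields}\label{sec:large}

From now on we assume Setting \ref{set:spn}.

\paragraph{Notation.}
We write $A$ also for the map that applies $A$ to every word, and $I$ for the map that applies $\iota$ to every word. Thus $S=AI$. Let $K$ be the group of translations of $V$, with projection $P=\E_{g\in K}U_g$, and put
\[
  K'=IKI,\qquad \Gamma_0=K\cup K'.
\]
Let $D$ be the group of invertible diagonal matrices, and let $D_i(a)\in D$ multiply the $i$-th word by $a$. For a unit vector $f\in\Hc_0$, set $|g|_f=\|U_gf-f\|$. Then
\[
  |gh|_f\le|g|_f+|h|_f,\qquad |g^{-1}|_f=|g|_f .
\]
The \emph{length} of a permutation with respect to a set $\Gamma$ is the least number of elements of $\Gamma$ whose product it is.

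\subsection{Reduction to an almost invariant vector}

\begin{proposition}\label{prop:reduce}
Let $\eta=1-\|\Lc^4\|_0^2$. There is a unit vector $f\in\Hc_0$ such that $|g|_f\le4\sqrt\eta$ for all $g$ in
\[
  \Gamma=A\Gamma_0A^{-1}\ \cup\ M^{-1}\Gamma_0M\ \cup\ (SMA)\Gamma_0(SMA)^{-1}.
\]
\end{proposition}

\begin{proof}
Both $A$ and $M$ normalize $K$. Hence $S^{-1}KS=K'$ and $SKS^{-1}=AK'A^{-1}$. Define
\begin{align*}
  K_1&=(SMS)K(SMS)^{-1}=(SMA)K'(SMA)^{-1}, & K_3&=M^{-1}KM=K,\\
  K_2&=SKS^{-1}=AK'A^{-1}=(SMA)K(SMA)^{-1}, & K_4&=(MSM)^{-1}K(MSM)=M^{-1}K'M .
\end{align*}
Then $\Gamma=K_1\cup K_2\cup K_3\cup K_4$. Let $P_j$ be the projection onto the vectors fixed by $K_j$. Since $\Lc=U_{MS}P$, moving the unitary factors to the two ends gives
\[
  \Lc^4=U_{MSMSM}\,P_4P_3P_2P_1\,U_{SMS}.
\]
So there is a unit vector $f\in\Hc_0$ with $\|P_4P_3P_2P_1f\|^2=1-\eta$. Put $f_0=f$ and $f_j=P_jf_{j-1}$. By Pythagoras, $\sum_{j=1}^4\|f_j-f_{j-1}\|^2=\eta$, so $\|f-f_j\|\le2\sqrt\eta$ for each $j$. Since $K_j$ fixes $f_j$, the claim follows.
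\end{proof}

\subsection{Scalings and linear shears}

We first work in a single word. Let $\tau_a(x)=x+a$. For $a\ne0$, following Carlitz \cite{Car}, put
\[
  W_a=\tau_a\circ(\iota\tau_{1/a}\iota)\circ\tau_a,\qquad Y_a=W_aW_1 .
\]
In characteristic two, $\frac1{x+a}+\frac1a=\frac{x}{a(x+a)}$. Checking the points $x=0$ and $x=a$ separately, we find
\begin{equation}\label{eq:W}
  W_a(0)=a,\qquad W_a(a)=0,\qquad W_a(x)=a^2/x\quad\text{otherwise}.
\end{equation}
Thus $Y_1=\mathrm{id}$, and for $a\ne1$,
\begin{equation}\label{eq:Y}
  Y_a(0)=a^2,\qquad Y_a(1)=a,\qquad Y_a(1/a)=0,\qquad Y_a(x)=a^2x\quad\text{otherwise}.
\end{equation}
So $W_1$ is close to $\iota$, and $Y_a$ is close to a scaling. Scalings on the two sides of the mixing layer then produce linear shears.

\begin{lemma}\label{lem:transvection}
Let $B$ be an input block of $M$, and let $i\in B$. Let the linear form $\lambda$ and the vector $u$ be supported on $B\setminus\{i\}$. Then the maps
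\[
  x\mapsto x+\lambda(x)e_i,\qquad x\mapsto x+x_iu
\]
have length at most $20$ with respect to $D\cup M^{-1}DM$.
\end{lemma}

\begin{proof}
Fix $l\in B'$. Let $w$ be the $l$-th row of $M$, viewed as a linear form, and let $v=M^{-1}e_l$. Both have support exactly $B$, and $w(v)=1$. For $\zeta\neq0$ the map $E(\zeta)=M^{-1}D_l(\zeta)M$ is
\[
  E(\zeta)x=x+(\zeta-1)\,w(x)\,v .
\]
Since $q\ge32$, we may choose $\zeta\notin\{0,1\}$ and then $a\notin\{0,1\}$ so that
\[
  s:=1+(\zeta-1)v_iw_i\ne0,\qquad \alpha:=1+(a-1)s\notin\{0,\,1-\zeta,\,-\zeta\}.
\]
Put $\zeta'=\alpha/(\alpha+\zeta-1)$ and $h=E(\zeta')D_i(a)E(\zeta)$.

We have $D_i(a)E(\zeta)e_i=\alpha e_i+(\zeta-1)w_iv$, and $w$ takes the value $w_i(\alpha+\zeta-1)$ on this vector. Hence
\[
  he_i=\alpha e_i .
\]
Next take $x$ with $x_i=0$ and $w(x)=1$, which is possible because $|B|\ge2$. The vector $D_i(a)E(\zeta)x$ has $i$-th word $a(\zeta-1)v_i$, and $w$ takes the value $\zeta+\alpha-a$ on it. Hence
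\[
  (hx)_i=\frac{(\zeta-1)(a-1)(\alpha+\zeta)}{\alpha+\zeta-1}\,v_i\ne0 .
\]
So $h$ does not preserve the hyperplane $\{x_i=0\}$. It does fix $\{x_i=w(x)=0\}$ pointwise. Writing $\ell(x)=w(x)-w_ix_i$, we conclude that
\[
  (h^{-1}x)_i=\alpha^{-1}x_i+\theta\,\ell(x)\qquad\text{for some }\theta\ne0 .
\]
Therefore
\[
  hD_i(a)h^{-1}D_i(a)^{-1}x=x+(a-1)\alpha\theta\,\ell(x)\,e_i ,
\]
and this map has length at most $8$. The form $\ell$ has support exactly $B\setminus\{i\}$. Conjugating by $D$ gives every $\lambda$ with this support, at length at most $10$. Any $\lambda$ supported on $B\setminus\{i\}$ is a sum of two such forms, which proves the first claim.

The matrix $(M^{T})^{-1}$ has the same blocks as $M$, and they are full. Applying the first claim to it and transposing proves the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:large}}

Let $A=\mathrm{id}$, let $M$ be full, and let $\max\{t,m\}\le\sqrt q$. Take $f$ and $\eta$ from Proposition \ref{prop:reduce}, and put
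\[
  \rho=4\sqrt\eta+\max\{t,m\}/\sqrt q .
\]
We will show that $1\le C\rho$.

\paragraph{Step 1: The exceptional points are negligible.}
Suppose that two permutations $g,g'$ of $V$ agree outside
\[
  Z=\{x:\ x_j\in Z_j\text{ for some }j\},\qquad |Z_j|\le3 .
\]
Let $\Zc\subset X_t$ be the set of tuples with a point in $Z$. Then $\|U_gf-U_{g'}f\|\le2\|\one_\Zc f\|$. The function $Pf$ is constant on $K$-orbits, and $\Zc$ occupies a fraction at most $3mt/q$ of each orbit. Also $\|f-Pf\|\le\max_{k\in K}|k|_f\le4\sqrt\eta$. Hence
\begin{equation}\label{eq:patch}
  \|U_gf-U_{g'}f\|\le2\|f-Pf\|+2\sqrt{3mt/q}\le C\rho .
\end{equation}

\paragraph{Step 2: Scalings and inversions.}
Every element of $\F$ is a square, so any $g\in D$ has the form $\operatorname{diag}(a_1^2,\dots,a_m^2)$. By \eqref{eq:Y}, $g$ agrees with $g'=(Y_{a_1},\dots,Y_{a_m})$ outside a set $Z$ as in Step 1. The map $g'$ has length at most $6$ with respect to $\Gamma_0$. So \eqref{eq:patch} gives $|g|_f\le C\rho$ for all $g\in D$.

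Let $I_i$ apply $\iota$ to the $i$-th word only. Comparing it with $W_1$ in that word, by \eqref{eq:W}, gives $|I_i|_f\le C\rho$ in the same way.

So far we have used only that $|g|_f\le4\sqrt\eta$ on $\Gamma_0$. The vector $U_Mf$ has this property too, because $|g|_{U_Mf}=|M^{-1}gM|_f$. Hence $|g|_f\le C\rho$ for all $g\in M^{-1}DM$ as well.

\paragraph{Step 3: Shears.}
Lemma \ref{lem:transvection} now applies with $B=\{1,\dots,m\}$. Its first family of maps gives
\[
  \|f-\Lambda f\|\le C\rho .
\]
For its second family $g_u(x)=x+x_iu$, with $u\in V_i$, we get $|g_u|_f\le C\rho$. Let $\tau\in K$ be the translation by $\omega e_i$. Then
\[
  \tau^{-1}I_i\,g_u\,I_i\,\tau(x)=x+\iota(x_i+\omega)\,u ,
\]
which is the shear in Lemma \ref{lem:main}(c). Each such shear therefore moves $f$ by at most $C\rho$, and so does their average $\Sc$. By that lemma,
\[
  \|f-\Pi_if\|\le\|f-\Sc f\|+2t/q\le C\rho\qquad(i=1,2).
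\]

\paragraph{Step 4: Conclusion.}
By Step 3 and Lemma \ref{lem:ideal},
\[
  1=\|f\|\le\|\Pi_2\Pi_1\Lambda f\|+\|f-\Pi_2f\|+\|f-\Pi_1f\|+\|f-\Lambda f\|\le C_0\rho
\]
for an absolute constant $C_0\ge1$. If $\max\{t,m\}\le\sqrt q/(2C_0)$, this forces $\eta\ge(8C_0)^{-2}$. Since $\|\Lc^4\|_0\le1-\eta/2$, the spectral gap follows. The bound on the number of rounds follows from \eqref{eq:tv} and $\|\Lc^r\|_0\le\|\Lc^4\|_0^{\lfloor r/4\rfloor}$. \qed

\section{All Values of $t$}\label{sec:all}

When $t$ is large compared with $q$, the exceptional points in \eqref{eq:W} and \eqref{eq:Y} can no longer be ignored. We now use them to generate alternating groups exactly.

\paragraph{Notation.}
Let $\Ac=\Alt(\F)^m$, acting word by word. Let $\Ac_{ij}$ be the group $\Alt(\F^2)$ acting on the words $i$ and $j$. Both groups are normalized by every permutation that acts word by word, in particular by $A$ and $S$. Translations and scalings of $\F$ are even, so $K$ and $D$ are contained in $\Ac$.

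\subsection{Generating local permutations}

We begin with a standard consequence of Jordan's theorem.

\begin{lemma}\label{lem:jordan}
Let $\Gamma'$ be a symmetric set of permutations of $N\ge5$ points. Suppose that it contains a $3$-cycle and generates a $2$-transitive group. Then every even permutation has length at most $3N^4$ with respect to $\Gamma'$.
\end{lemma}

\begin{proof}
A primitive group with a $3$-cycle contains the alternating group \cite[Theorem 3.3A]{DM}, so it is $3$-transitive. Its Schreier graph on ordered triples is thus connected, with fewer than $N^3$ vertices. By conjugation, every $3$-cycle has length at most $2N^3+1$. Every even permutation is a product of at most $N$ three-cycles.
\end{proof}

A sharper analysis of the one-word problem is given in \cite{JLMPTV}. The following crude bound is enough here.

\begin{lemma}\label{lem:one}
Every element of $\Ac$ has length at most $Cq^4$ with respect to $\Gamma_0$.
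\end{lemma}

\begin{proof}
Consider first a single word. For $a\notin\F_2$, formula \eqref{eq:Y} shows that $Y_aY_{1/a}$ is the double transposition $(0\;\,1)(a\;\,a^2)$. For $a\notin\F_4$ the points $a,a^2,a^4$ are distinct, so
\[
  (Y_aY_{1/a})(Y_{a^2}Y_{1/a^2})=(a\;\,a^2)(a^2\;\,a^4)
\]
is a $3$-cycle. Its length is at most $24$.

Translations act transitively on the ordered pairs with a given difference. Given $a\ne0$, choose $x$ with $x,x+1\notin\{0,1,1/a\}$. Then $Y_a$ sends $(x,x+1)$ to a pair with difference $a^2$, which is an arbitrary nonzero element. So the generated group is $2$-transitive, and Lemma \ref{lem:jordan} gives the bound for one word.

The groups $K$ and $K'$ are direct products over the words. After padding with identities, the $m$ factorizations can therefore be run in parallel, at the cost of a factor of two.
\end{proof}

\begin{lemma}\label{lem:two}
If $i\ne j$ lie in the same input block of $M$, then every element of $\Ac_{ij}$ has length at most $Cq^8$ with respect to $\Ac\cup M^{-1}\Ac M$.
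\end{lemma}

\begin{proof}
All permutations below act only on the words $i$ and $j$, which we call $x$ and $y$. By Lemma \ref{lem:transvection}, the elementary matrices have bounded length. So does every element of the $2$-transitive group $H=\F^2\rtimes SL_2(\F)$. By Lemma \ref{lem:jordan} with $N=q^2$, it suffices to find a $3$-cycle of bounded length.

Let $\sigma$ be a $3$-cycle of $\F$ with support $\Sigma$, and put
\[
  g(x,y)=(\sigma(x),\,y),\qquad h(x,y)=(x,\,\sigma(x+y)+x).
\]
Both have bounded length, since $h$ is the conjugate of an element of $\Ac$ by an elementary matrix. Their supports $\{x\in\Sigma\}$ and $\{x+y\in\Sigma\}$ meet in $9$ points. A commutator moves at most three times as many points as the two supports have in common. So the support $O$ of $k=[g,h]$ has at most $27$ points.

Moreover, $k\ne\mathrm{id}$. Otherwise $g$ would preserve the support of $h$, and $\Sigma$ would be invariant under the nonzero translation by $x+\sigma(x)$, for $x\in\Sigma$. This is impossible in characteristic two, because $|\Sigma|$ is odd.

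Fix $z\in O$, and let $p$ be uniform in the stabilizer of $z$ in $H$. By $2$-transitivity,
\[
  \E\,\big|p(O\setminus\{z\})\cap(O\setminus\{z\})\big|\le\frac{26^2}{q^2-1}<1 .
\]
So for some $p$, the supports of $k$ and $pkp^{-1}$ meet in exactly one point. The commutator of two such permutations is a $3$-cycle.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:all} and Corollary \ref{cor:poly}}

Identify $\F$ with $\{0,1\}^b$, so that $V=\{0,1\}^n$. A \emph{gate} applies a permutation of $\{0,1\}^3$ to three of the $n$ bits. We use the following result.

\begin{theorem}[\cite{CHHLMT}]\label{thm:circuits}
Let $n\ge4$. Let $g$ be the gate given by three uniformly chosen bit positions and a uniform permutation of $\{0,1\}^3$. Then $\|\E\,U_g\|_0\le1-cn^{-3}$ for all $1\le t\le2^n-2$.
\end{theorem}

The earlier gap of Brodsky and Hoory \cite{BH}, which is inverse polynomial in $n$ and $t$, would also suffice for Corollary \ref{cor:poly}.

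\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $f,\eta,\Gamma$ be as in Proposition \ref{prop:reduce}, and measure lengths with respect to $\Gamma$. Conjugate Lemma \ref{lem:one} by $A$, by $M^{-1}$ and by $SMA$. This shows that every element of
\[
  \Ac=S\Ac S^{-1},\qquad M^{-1}\Ac M,\qquad S(M\Ac M^{-1})S^{-1}
\]
has length at most $Cq^4$.

By Lemma \ref{lem:two}, the elements of $\Ac_{ij}$ have length at most $Cq^{12}$ when $i,j$ share an input block. Now apply Lemma \ref{lem:two} to $M^{-1}$, whose input blocks are the output blocks of $M$, and conjugate by $S$. Since $S\Ac_{ij}S^{-1}=\Ac_{ij}$, the same bound holds when $i,j$ share an output block. It therefore holds for every edge $ij$ of the connected graph in (M).

Exchanging two bit positions within one word, or within two words, is an even permutation of $\F$ or $\F^2$, respectively. Following a path in the graph, we see that the exchange of any two bit positions has length at most $Cmq^{12}$. Any gate is conjugate, by at most three such exchanges, to a gate inside the first word. That gate lies in $\Ac$, because $b\ge4$. So every gate $g$ has length at most $Cmq^{12}$, and
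\[
  |g|_f\le Cmq^{12}\sqrt\eta .
\]
On the other hand, for the random gate of Theorem \ref{thm:circuits},
\[
  \E\,|g|_f^2=2-2\operatorname{Re}\langle\E\,U_gf,f\rangle\ge2cn^{-3}.
\]
Since $m\le n$, we obtain $\eta\ge c\,q^{-24}n^{-5}$. The conclusion follows from $\|\Lc^4\|_0\le1-\eta/2$ and \eqref{eq:tv}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
If $\max\{t,m\}\le c\sqrt q$, apply Theorem \ref{thm:large}. Otherwise $q\le C(tn)^2$, and we apply Theorem \ref{thm:all}.
\end{proof}

\end{document}
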